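\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.3cm,vmargin=3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\GL{\mathrm{GL}}
\newcommand\OO{\mathrm{O}}
\newcommand\GO{\mathrm{GO}}
\newcommand\A{\mathbb{A}}
\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\cP{\mathcal{P}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\hgt{\mathsf{h}}
\newcommand\sw{\mathrm{sw}}
\newcommand\diag{\operatorname{diag}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\re{\operatorname{Re}}
\newcommand\Res{\operatorname{Res}}
\newcommand\half{\tfrac12}

\title{Orthogonal Periods on $\GL_n$ and Jacquet's Conjecture}
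\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{\bf Introduction}

This paper has a point of resemblance with an argument near the end of the article \cite{GW} of Gan and Wan. Before recalling that argument, we describe our problem.

Let $F$ be a number field with adele ring $\A$, and let $n\ge 2$. An invertible symmetric matrix $T\in \GL_n(F)$ defines an orthogonal group $\OO(T)=\{h:{}^thTh=T\}$. For a cusp form $\varphi$ on $\GL_n(\A)$, one has the period
\[ P_T(\varphi)=\int_{\OO(T)(F)\backslash \OO(T)(\A)}\varphi(h)\,dh. \]
A cuspidal representation $\pi$ is called \emph{distinguished} if $P_T$ is nonzero on $\pi$ for some $T$. In 1991, Jacquet \cite{J} conjectured that the distinguished representations are those which arise from the double cover of $\GL_n$ by the metaplectic correspondence of Flicker and Kazhdan \cite{FK}.

The variety $X$ of invertible symmetric matrices is spherical. However, its roots are of type N, so that it lies outside the period conjectures of Sakellaridis and Venkatesh \cite{SV}. Local multiplicity one fails for $X$, and $P_T$ is not expected to be an Euler product. One may nevertheless ask the three questions which are treated for hyperboloids in \cite{GW}.

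\begin{itemize}
\item[(a)] In the smooth setting: which generic unitary representations of $\GL_n(F_v)$ carry a nonzero linear form invariant under some orthogonal group?
\item[(b)] In the $L^2$-setting: the Plancherel formula for $X(F_v)$ is built from the integrals of matrix coefficients over orthogonal groups. For which representations are these integrals nonzero?
\item[(c)] In the global setting: which cuspidal representations are distinguished?
\end{itemize}

Jacquet's conjecture suggests one answer to all three. A generic unitary representation of $\GL_n(F_v)$ is induced from essentially square-integrable representations $\delta_1,\dots,\delta_r$. Following \cite{FK}, it is called \emph{metic} if the central character of each $\delta_i$ is trivial on $-1$. This is the condition which describes the image of the local metaplectic correspondence.

For $\mathrm{PGL}_2$, the conjecture follows from the work of Waldspurger \cite{W1,W2}. For larger $n$, most efforts have followed Jacquet's proposal of comparing two relative trace formulae. The fundamental lemma was proved by Mao \cite{Mao} for $n=3$, and by Do \cite{Do} for all $n$ in positive characteristic. Offen \cite{Of} studied the relevant orbital integrals. For $n=3$, a lifting through the double cover of $F_4$ was investigated by Ginzburg \cite{Gi}. On the local side, question (a) was answered for supercuspidal representations in odd residual characteristic by Hakim--Lansky \cite{HL}, Hakim \cite{Ha} and Zou \cite{Zou}. We know of no earlier proof that cuspidal lifts are distinguished for general $n$.

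We shall answer (a), (b) and (c) for every $n$, with no condition at any place. More precisely:

\begin{itemize}
\item over every local field of characteristic zero, the answer to both (a) and (b) is the set of metic representations (Theorem \ref{T:local});
\item a suitable sum over $T$ of the forms $P_T\otimes P_T$ has a leading Laurent coefficient which is an Euler product, with local factors given by the integrals in (b) (Theorem \ref{T:inner} and Proposition \ref{P:local});
\item a cuspidal representation is distinguished if and only if all its local components are metic (Theorem \ref{T:global});
\item in particular, every cuspidal lift from the double cover is distinguished, as Jacquet predicted (Corollary \ref{C:jacquet}).
\end{itemize}

We do not construct automorphic forms on the double cover. Our theorem identifies the converse part of Jacquet's conjecture with the assertion that an everywhere metic cuspidal representation is a global lift. That assertion does not involve periods, and for it we can only refer to \cite{Fl} when $n=2$ and to \cite{FK}, which imposes local hypotheses, in general.

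The point of resemblance with \cite[\S12]{GW} is the following. Gan and Wan pass periods through a kernel function in both directions. When the two computations are compared, an unknown global constant is multiplied by its own conjugate, and the local terms are matched by the $L^2$-theory. In this way they dispense with the Rallis inner product formula. For general $n$, no theta correspondence is known which sees $P_T$. As kernel we use instead an Eisenstein series on $\GL_{2n}$, near the point where its residue is a Speh representation, and we compute its period over $\OO(n,n)$. The open orbits multiply the unknown period by itself. The closed orbit gives a Petersson product and an intertwining operator, hence an Euler product. The two contributions are forced to have the same pole.

The computation of periods of truncated Eisenstein series goes back to Jacquet--Rallis \cite{JR} and Jacquet--Lapid--Rogawski \cite{JLR}. The double pole which we exploit is visible in rank one in Zagier's version of the Rankin--Selberg method \cite{Za}. The work closest to ours in method is that of Matringe, Offen and Yang \cite{MOY}, who derive local-global principles from poles of intertwining periods for other symmetric pairs. For their pairs the open orbit is Eulerian and the closed orbit carries the unknown period. Here the roles are exchanged, and there are infinitely many open rational orbits.

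The paper is organized as follows. In \S2 we introduce the local integrals, and show that only metic representations can be distinguished. In \S3 we pass to $\GL_{2n}$ and prove a local identity. The global formula is established in \S4. In \S5 we apply it to an auxiliary cusp form in order to treat the $p$-adic discrete series, which completes the local theory. The global problem is resolved in \S6.

\section{\bf Orthogonal Periods over Local Fields}

In this section and the next, $k$ is a local field of characteristic zero, and algebraic groups are identified with their $k$-points. When $k$ is archimedean, representations are smooth Fr\'echet representations of moderate growth, tensor products are completed, and linear forms are continuous. We write $\nu=|\det|$, and $\times$ denotes normalized parabolic induction.

\subsection{\bf Metic representations.}
A representation of $\GL_n(k)$ will be called \emph{almost tempered} if it has the form
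\[ \pi=\delta_1\nu^{e_1}\times\dots\times\delta_r\nu^{e_r},\qquad -\half<e_i<\half, \]
with each $\delta_i$ a unitary discrete series representation. Such a product is irreducible and determines its factors up to order. Every irreducible generic unitary representation is almost tempered \cite{Ta,Vo}. In particular this applies to the local components of a unitary cuspidal representation.

\begin{defn}
The representation $\pi$ is \emph{metic} if $\delta_i(-1)=1$ for every $i$.
\end{defn}

A spherical generic unitary representation is induced from unramified characters, and so is metic.

We recall two standard facts about an almost tempered $\pi$ (see \cite{Ca,Wal}). First, its matrix coefficients are majorized by the spherical function with exponents $e_i$. Thus there is an $e<\half$ such that, for $a=\diag(a_1,\dots,a_n)$ with $|a_1|\ge\dots\ge|a_n|$,
\begin{equation}\label{E:bound}
 |\langle\pi(a)v,v'\rangle|\le C(v,v')\prod_i|a_i|^{-(n+1-2i)/2}\max(|a_i|,|a_i|^{-1})^{e}.
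\end{equation}
In the archimedean case $C(v,v')$ is a product of continuous seminorms.

Second, the exponents of Jacquet modules occur in the asymptotics of matrix coefficients. Let $1\le d\le n$. Suppose that $\chi(t)$ is an eigenvalue of $\diag(t1_d,1_{n-d})$ on the normalized Jacquet module of type $(d,n-d)$, or of $\diag(1_{n-d},t^{-1}1_d)$ on that of type $(n-d,d)$. Writing $|\chi(t)|=|t|^{\re\chi}$, we deduce from (\ref{E:bound}) that
\begin{equation}\label{E:exp}
 \re\chi>-d/2 .
\end{equation}

\subsection{\bf Integration of matrix coefficients.}
For an invertible symmetric $T\in\GL_n(k)$, set
\[ \cP_T(v,v')=\int_{\OO(T)}\langle\pi(h)v,v'\rangle\,dh,\qquad v\in\pi,\ v'\in\pi^\vee. \]
For tempered representations of $p$-adic groups, the following lemma is in \cite{GO}.

\begin{lem}\label{L:conv}
If $\pi$ is almost tempered, this integral converges absolutely. It defines an $\OO(T)\times\OO(T)$-invariant form on $\pi\otimes\pi^\vee$.
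\end{lem}

\begin{proof}
Let $l$ be the Witt index of $T$. In a suitable basis, the Cartan decomposition of $\OO(T)$ involves the elements
$\diag(t_1,\dots,t_l,1,\dots,1,t_l^{-1},\dots,t_1^{-1})$ with $|t_1|\ge\dots\ge|t_l|\ge1$,
and the density of the Haar measure is $O(\prod_i|t_i|^{n-2i})$. By (\ref{E:bound}), the matrix coefficient is $O(\prod_i|t_i|^{-(n+1-2i)+2e})$. The product of the two is $O(\prod_i|t_i|^{2e-1})$, which is integrable.
\end{proof}

Whether $\cP_T$ vanishes depends only on the equivalence class of $T$. It is unaffected by unramified twists of $\pi$, because $\det h=\pm1$ on $\OO(T)$.

\begin{lem}\label{L:ind}
Let $\sigma_1,\sigma_2$ be almost tempered, with $\cP_{T_i}\ne0$ on $\sigma_i$. Then $\cP_{T_1\oplus T_2}\neq0$ on $\sigma_1\times\sigma_2$.
\end{lem}

\begin{proof}
Let $Q$ be the inducing parabolic subgroup and $T=T_1\oplus T_2$. The set $Q\cdot\OO(T)$ is open, and $Q\cap\OO(T)$ is the group $L=\OO(T_1)\times\OO(T_2)$. Take $f\in\sigma_1\times\sigma_2$ and $f'\in\sigma_1^\vee\times\sigma_2^\vee$ supported in this open set, compactly modulo $Q$. Up to a positive constant, $\langle\pi(h)f,f'\rangle$ equals $\int_{L\backslash\OO(T)}\langle f(xh),f'(x)\rangle\,dx$. Hence
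\[ \cP_T(f,f')=c\int_{L\backslash\OO(T)}\int_{L\backslash\OO(T)}(\cP_{T_1}\otimes\cP_{T_2})(f(y),f'(x))\,dy\,dx \]
with $c>0$. The rearrangement is justified by Lemma \ref{L:conv} and the compactness of the supports. The restrictions of $f$ and $f'$ to $\OO(T)$ are arbitrary compactly supported smooth sections over $L\backslash\OO(T)$, so the right side can be made nonzero.
\end{proof}

\subsection{\bf Discrete series.}
The archimedean discrete series can be handled directly.

\begin{lem}\label{L:arch}
Let $\delta$ be a unitary discrete series representation of $\GL_n(k)$ with $\delta(-1)=1$. If $n=1$ or $k$ is archimedean, then $\cP_T\ne0$ on $\delta$ for some $T$.
\end{lem}

\begin{proof}
For $n=1$ we have $\OO(T)=\{\pm1\}$. The only other case is $k=\R$ and $n=2$, with $\delta$ of even weight $\kappa$. Take $T=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and let $v$ be a unit vector of weight $\kappa$. The coefficient $\langle\delta(h)v,v\rangle$ vanishes when $\det h<0$. At $\diag(t,t^{-1})$ it equals $(2/(t+t^{-1}))^\kappa$, which is positive.
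\end{proof}

In the $p$-adic case we shall use a theorem of Sakellaridis and Venkatesh. It applies to $X$ because symmetric varieties are wavefront and because, by Lemma \ref{L:conv}, $X$ is strongly tempered.

\begin{prop}[{\cite[Theorem 6.4.1]{SV}}]\label{P:SV}
Let $k$ be $p$-adic and let $\delta$ be a unitary discrete series representation of $\GL_n(k)$. If $\Hom_{\OO(T)}(\delta,\C)\neq0$ for some $T$, then $\cP_T\ne0$ on $\delta$ for some $T$.
\end{prop}

\subsection{\bf A necessary condition.}

\begin{prop}\label{P:nec}
If $\pi$ is almost tempered and $\Hom_{\OO(T)}(\pi,\C)\neq0$, then $\pi$ is metic.
\end{prop}

\begin{proof}
We argue by induction on the number $r$ of factors. If $r=1$, the claim holds because $-1\in\OO(T)$. Otherwise write $\pi=\sigma_1\times\sigma_2$, where $\sigma_i$ is an almost tempered representation of $\GL_{n_i}(k)$ with fewer factors. Let $V=k^n$, with the form $T$. We view $\pi$ as a space of sections over the Grassmannian of $n_1$-dimensional subspaces $W\subset V$. The fibre at $W$ is the representation $(\sigma_1\otimes\sigma_2)\delta_Q^{1/2}$ of $\GL(W)\times\GL(V/W)$, where $\delta_Q$ is the modulus character of the inducing parabolic subgroup.

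By Witt's theorem, $\OO(T)$ has finitely many orbits on the Grassmannian. The open ones are those of nondegenerate subspaces. Suppose that the given invariant form is nonzero on the sections supported in an open orbit. Then $\sigma_1\otimes\sigma_2$ has a nonzero form invariant under $\OO(W)\times\OO(W^\perp)$, and we conclude by induction.

It remains to show that no other orbit supports an invariant form. Let $W$ have a radical $R$ of dimension $d\geq1$, and write
\[ V=R\oplus W_1\oplus W_2\oplus R^*,\qquad W=R\oplus W_1,\qquad W^\perp=R\oplus W_2,\qquad m_i=\dim W_i. \]
The stabilizer $B$ of $W$ in $\OO(T)$ is $(\GL(R)\times\OO(W_1)\times\OO(W_2))\ltimes N$. Here $N$ is the unipotent radical of the parabolic subgroup stabilizing $R$. The image of $N$ in $\GL(W)\times\GL(V/W)$ is the product of the standard unipotent radicals of types $(d,m_1)$ and $(m_2,d)$. The conormal space to the orbit is $\Sym^2R$, on which $N$ acts trivially.

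By Bruhat theory, an invariant form supported on this orbit yields a nonzero element of
\[ \Hom_B\big((\sigma_1\otimes\sigma_2)\delta_Q^{1/2}\otimes \mathcal J,\ \delta_B\big). \]
Here $\mathcal J=\C$ if $k$ is $p$-adic. If $k$ is archimedean, $\mathcal J$ is a symmetric power of the complexified conormal space. Such an element factors through the two Jacquet modules.

Let $a(t)\in B$ act by $t$ on $R$, by $t^{-1}$ on $R^*$ and trivially on $W_1\oplus W_2$. With $m=m_1+m_2$, we have
\[ \delta_B(a(t))=|t|^{dm+d(d-1)},\qquad \delta_Q(a(t))^{1/2}=|t|^{dm/2+d^2}. \]
The normalizing factors of the two Jacquet modules have product $|t|^{dm/2}$. The eigenvalues of $a(t)$ on $\mathcal J$ have absolute value $|t|^j$ with $j\ge0$. Therefore $a(t)$ has an eigenvalue $\chi_1\chi_2$ on the tensor product of the normalized Jacquet modules with
\[ \re\chi_1+\re\chi_2=-d-j\le-d. \]
This contradicts (\ref{E:exp}).
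\end{proof}

\section{\bf The Doubled Group}

\subsection{\bf Orbits.}\label{SS:orbits}
The notation of this subsection is used over both local and global fields. Let $G=\GL_{2n}$, and put
\[ m(a,b)=\begin{pmatrix}a&0\\0&b\end{pmatrix},\qquad u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad w=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad a^\iota={}^ta^{-1}, \]
with blocks of size $n$. Let $P=MU$ be the parabolic subgroup consisting of the elements $m(a,b)u(x)$, and let $H=\OO(w)$. Then $P_H=P\cap H=M_HU_H$, where
\[ M_H=\{m(a,a^\iota)\},\qquad U_H=\{u(x):{}^tx=-x\}. \]
The modulus character of $P_H$ is $|\det a|^{n-1}$.

The coset $Pg$ corresponds to the subspace $W=g^{-1}W_0$, where $W_0$ is spanned by the first $n$ basis vectors. By Witt's theorem, the orbits of the rational points of $H$ are classified by the isometry class of $W$. There are three kinds.

\begin{itemize}
\item The isotropic subspaces form the closed orbit $P_H\backslash H$.
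\item The radical of $W$ may have dimension strictly between $0$ and $n$. As in the proof of Proposition \ref{P:nec}, the unipotent radical of the stabilizer then maps onto the unipotent radical of a proper parabolic subgroup of $M$.
\item The nondegenerate subspaces form the open orbits. These are indexed by the equivalence classes of invertible symmetric matrices $T$. A representative $\eta_T$ is given by
\[ \eta_T^{-1}=\begin{pmatrix}-T&T\\1&1\end{pmatrix},\qquad\text{so that}\qquad {}^t\eta_T^{-1}\,w\,\eta_T^{-1}=m(-2T,2T). \]
Its stabilizer is $H_T=\eta_T^{-1}(\OO(T)\times\OO(T))\eta_T$.
\end{itemize}

The centralizer of $u(T)$ in $M_H$ is $L_T=\{m(b^\iota,b):b\in\OO(T)\}$. Direct multiplication gives
\begin{equation}\label{E:eta}
 w\,u(T)=\begin{pmatrix}1&1\\0&2T\end{pmatrix}\eta_T,\qquad \eta_T\,m(b^\iota,b)\,\eta_T^{-1}=m(b,b)\quad\text{for }b\in\OO(T).
\end{equation}
Thus $L_T$ is the diagonal subgroup of $H_T$.

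Let $K$ be the standard maximal compact subgroup of $G$, and put $K_H=K\cap H$. Then $H=P_HK_H$, both locally and adelically. Define a height function by $\hgt(u\,m(a,b)\,\kappa)=|\det a|/|\det b|$ for $\kappa\in K$. If $\xi_0$ is the wedge product of the first $n$ basis vectors and $\|\cdot\|$ is the standard norm on the $n$-th exterior power, then
\begin{equation}\label{E:height}
 \hgt(g)=|\det g|^{-1}\,\|g^{-1}\xi_0\|^{-2}.
\end{equation}
The form $w$ induces an $H$-invariant pairing $(\ ,\ )$ on this exterior power, and $|(\xi,\xi')|\le\|\xi\|\,\|\xi'\|$.

\subsection{\bf The closed orbit.}
Let $\pi$ be an irreducible generic unitary representation of $\GL_n(k)$. Since $\pi\circ\iota\cong\pi^\vee$, there is a nondegenerate form $\beta$ on $\pi\otimes\pi$ which is invariant under the operators $\pi(a)\otimes\pi(a^\iota)$.

Let $I(s)=\pi\nu^s\times\pi\nu^{-s}$. Its elements are the smooth functions $f:G\to\pi\otimes\pi$ with
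\[ f(u\,m(a,b)g)=|\det a/\det b|^{s+n/2}\,(\pi(a)\otimes\pi(b))f(g). \]
A section $f_s$ is \emph{flat} if its restriction to $K$ is independent of $s$. By a \emph{holomorphic section} we mean a finite combination of flat ones with holomorphic coefficients. The intertwining operator $M(s):I(s)\to I(-s)$ is defined for $\re s\gg0$ by
\[ M(s)f(g)=\sw\int_Uf(wug)\,du, \]
where $\sw$ exchanges the two tensor factors. It is a product of rank one operators for discrete series at the parameters $2s+e_i-e_j$. So it is holomorphic for $\re s\ge\half$.

For every $s$, we define a linear form on $I(s)$ by
\[ \cL(f)=\int_{K_H}\beta(f(\kappa))\,d\kappa, \]
where $K_H$ has volume one. Restriction to the closed orbit is surjective onto the sections over that orbit, so $\cL\ne0$. On $I(-\half)$ it is the invariant integral over $P_H\backslash H$.

\subsection{\bf A local identity.}
The next proposition links the closed orbit to the open ones. Put
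\[ \cP_T^\beta(v_1\otimes v_2)=\int_{\OO(T)}\beta\big(\pi(2T)v_2\otimes\pi(b)v_1\big)\,db. \]
This is the form $\cP_T$, composed with an isomorphism of $\OO(T)$-modules from $\pi$ to $\pi^\vee$ in the second variable.

\begin{prop}\label{P:local}
There is a constant $c_T>0$ such that, if $f\in I(\half)$ is supported in $P\eta_TH$, then
\[ \cL\big(M(\half)f\big)=c_T\int_{H_T\backslash H}\cP_T^\beta\big(f(\eta_Th)\big)\,dh. \]
In particular, if $\cP_T\ne0$ on $\pi$, then $\cL\circ M(\half)$ is nonzero on the functions supported in $P\eta_TH$.
\end{prop}

\begin{proof}
Extend $f$ to a flat section $f_s$, and put $\Phi_s(g)=\beta(\sw f_s(wg))$. For $\re s\gg0$ we have an absolutely convergent integral
\[ \cL(M(s)f_s)=\int_{K_H}\int_{U_H}\int_{\{x={}^tx\}}\Phi_s(u(x)u'\kappa)\,dx\,du'\,d\kappa. \]
The subspace attached to $wu(x)$ carries the form $-2x$. So only the matrices $x=aT\,{}^ta$ contribute. For such $x$ we have $u(x)=m\,u(T)m^{-1}$ with $m=m(a,a^\iota)$. The measure $dx$ is a constant multiple of $|\det a|^{n+1}dm$ on $M_H/L_T$, and $\Phi_s(mg)=|\det a|^{-2s-n}\Phi_s(g)$. Replacing $m$ by $m^{-1}$ and using the Iwasawa decomposition of $H$, we obtain
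\begin{equation}\label{E:weighted}
 \cL(M(s)f_s)=c\int_{L_T\backslash H}\Phi_s(u(T)h)\,\hgt(h)^{s-1/2}\,dh
\end{equation}
with $c>0$ independent of $s$.

By (\ref{E:eta}), the integrand is supported in $H_T\Omega$ for a compact set $\Omega\subset H$. We claim that $\hgt$ is bounded on this set. The vector $\xi=\eta_T^{-1}\xi_0$ is preserved up to sign by $H_T$, and $(\xi_0,\xi)\ne0$. So for $h\in H_T$,
\[ \|h^{-1}\xi_0\|\,\|\xi\|\ \ge\ |(h^{-1}\xi_0,\xi)|=|(\xi_0,\xi)|>0, \]
and the claim follows from (\ref{E:height}).

We represent $L_T\backslash H_T$ by the elements $h_b=\eta_T^{-1}m(b,1)\eta_T$, with $b\in\OO(T)$. By (\ref{E:eta}),
\[ \Phi_s(u(T)h_bh)=|\det 2T|^{-s-n/2}\,\beta\big(\sw\,(\pi(b)\otimes\pi(2T))f_s(\eta_Th)\big). \]
Lemma \ref{L:conv} now shows that the right side of (\ref{E:weighted}) converges absolutely and locally uniformly for $\re s\ge\half$. So (\ref{E:weighted}) remains true at $s=\half$, where it is the asserted identity.

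For the last statement, note that $h\mapsto f(\eta_Th)$ can be any compactly supported smooth section over $H_T\backslash H$.
\end{proof}

\subsection{\bf Vanishing to first order.}
For a $p$-adic discrete series, we do not yet know whether $\cL\circ M(\half)$ is nonzero. The following substitute holds whatever the central character may be.

\begin{lem}\label{L:first}
Let $k$ be $p$-adic and let $\pi$ be a unitary discrete series representation. For each $f'\in I(-\half)$, there is a holomorphic section $\phi_s$ such that
\[ M(s)\phi_s=(s-\half)f'+O\big((s-\half)^2\big). \]
\end{lem}

\begin{proof}
The vectors $f'$ with this property form a $G$-submodule $I'$ of $I(-\half)$. Taking $\phi_s=(s-\half)f_s$, we see that $I'$ contains the image $Z\neq0$ of $M(\half)$. The representation $I(-\half)$ is induced from two linked segments, so it has length two \cite{Ze}. It therefore suffices to show that $I'\neq Z$.

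Let $\lambda_s$ be the Jacquet integral on $I(s)$. It is entire in $s$, and for each $s$ it spans the space of Whittaker functionals. By Shahidi \cite{Sh},
\[ \lambda_{-s}\circ M(s)=c\,\gamma(2s,\pi\times\pi^\vee,\psi)^{-1}\lambda_s,\qquad c\neq0. \]
The factor $L(z,\pi\times\pi^\vee)$ has a simple pole at $z=0$ and is regular and nonzero at $z=1$. So the scalar on the right has a simple zero at $s=\half$.

It follows that $\lambda_{-1/2}$ vanishes on $Z$, and hence $Z$ is not generic. Consequently there is an $f\in\ker M(\half)$ with $\lambda_{1/2}(f)\ne0$. For the flat section through $f$, the derivative $f'$ of $M(s)f_s$ at $s=\half$ lies in $I'$ and satisfies $\lambda_{-1/2}(f')\ne0$. Thus $f'\notin Z$.
\end{proof}

\section{\bf An Inner Product Formula}

We now work over the number field $F$, with $n\ge2$, and write $[H]=H(F)\backslash H(\A)$. This quotient has finite volume. Let $\pi=\otimes_v\pi_v$ be a unitary cuspidal representation of $\GL_n(\A)$.

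\subsection{\bf Eisenstein series.}
The functions $a\mapsto\varphi(a^\iota)$, for $\varphi\in\pi$, span a cuspidal representation isomorphic to $\pi^\vee$. By multiplicity one, it is $\bar\pi$. Hence the form
\[ \beta(\varphi_1\otimes\varphi_2)=\int_{\GL_n(F)\backslash\GL_n(\A)^1}\varphi_1(a)\varphi_2(a^\iota)\,da \]
is nonzero. It factors as $\beta=\otimes_v\beta_v$, where $\beta_v$ takes the value $1$ on the spherical vectors for almost all $v$.

We define $I(s)$, $M(s)$ and $\cL$ adelically, by the formulae of \S3. Then $\cL=\otimes_v\cL_v$. All sections in this section are $K$-finite. Evaluating at the identity of $M$, we also regard $f_s$ as a scalar function on $U(\A)M(F)\backslash G(\A)$, and we let $E(f_s)$ be the associated Eisenstein series.

Suppose that $f_s=\otimes_vf_{v,s}$, where $f_{v,s}$ is the normalized spherical vector $f^\circ_{v,s}$ outside a sufficiently large finite set $S$ of places. Then
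\begin{equation}\label{E:GK}
 M(s)f_s=\frac{L^S(2s,\pi\times\pi^\vee)}{L^S(2s+1,\pi\times\pi^\vee)}\ \bigotimes_{v\in S}M_v(s)f_{v,s}\otimes\bigotimes_{v\notin S}f^\circ_{v,-s}.
\end{equation}
By Jacquet and Shalika \cite{JS}, the ratio of L-functions has a simple pole at $s=\half$. Its residue is
\[ c^S(\pi)=\frac{\Res_{z=1}L^S(z,\pi\times\pi^\vee)}{2\,L^S(2,\pi\times\pi^\vee)}\ne0. \]

The only proper standard parabolic subgroup along which $E(f_s)$ has a nonzero constant term is $P$, and this constant term is $f_s+M(s)f_s$. The series $E(f_s)$ is holomorphic wherever its constant term is \cite[IV.1]{MW}. Arthur's truncation \cite{A}, with a sufficiently large parameter $Y>1$, thus takes the form
\[ \Lambda^YE(f_s)(g)=E(f_s)(g)-\sum_{\gamma\in P(F)\backslash G(F)}(f_s+M(s)f_s)(\gamma g)\,1_{\hgt(\gamma g)>Y}. \]
This function is rapidly decreasing, locally uniformly in $s$ away from the poles of $E(f_s)$. So its integral over $[H]$ is meromorphic in $s$, and is holomorphic wherever $E(f_s)$ is.

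\subsection{\bf The open and closed contributions.}
We define
\begin{equation}\label{E:J}
 J(f_s)=\sum_{T}\int_{H_T(\A)\backslash H(\A)}(P_T\otimes P_T)\big(f_s(\eta_Th)\big)\,dh,
\end{equation}
where $T$ runs over the equivalence classes of invertible symmetric matrices over $F$. If $\pi$ is not distinguished, every term is zero.

\begin{prop}\label{P:MS}
The expression (\ref{E:J}) converges absolutely for $\re s\gg0$ and continues meromorphically to $\C$. For a suitable Haar measure on $H(\A)$,
\begin{equation}\label{E:MS}
 \int_{[H]}\Lambda^YE(f_s)(h)\,dh=J(f_s)+\frac{Y^{s+1/2}}{s+\half}\,\cL(f_s)-\frac{Y^{1/2-s}}{s-\half}\,\cL(M(s)f_s).
\end{equation}
\end{prop}

\begin{proof}
We may assume that $f_s$ is flat. For $\re s\gg0$,
\[ \Lambda^YE(f_s)(g)=\sum_{\gamma\in P(F)\backslash G(F)}\theta_s(\gamma g),\qquad\text{where}\quad \theta_s=f_s\,1_{\hgt\le Y}-M(s)f_s\,1_{\hgt>Y}. \]
Cusp forms decrease rapidly, and each of the two terms of $\theta_s$ decays in its own range of $\hgt$. So, for any given $N$ and for $\re s$ large enough, $|\theta_s(g)|\ll\|g\|_P^{-N}$. Here $\|\cdot\|_P$ is a height on $U(\A)M(F)\backslash G(\A)$ modulo the centre.

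It follows that $\sum_\gamma|\theta_s(\gamma g)|$ is bounded, by the usual estimate for pseudo-Eisenstein series (compare \cite[II.1.10]{MW}). Indeed, $\sum_\gamma\|\gamma g\|_P^{-N_0}$ has moderate growth for some $N_0$, while each $\|\gamma g\|_P$ dominates a positive power of the height of $g$ in $G(F)\backslash G(\A)$ modulo the centre. We may therefore unfold the integral over $[H]$ according to the orbits of \S\ref{SS:orbits}.

\emph{The intermediate orbits.} We integrate first over the unipotent radical of the stabilizer. This leaves $\hgt$ unchanged and produces a constant term of a cusp form on $M$. So these orbits contribute zero.

\emph{The open orbits.} Let $\xi=\eta_T^{-1}\xi_0$. This is a rational vector with $(\xi,\xi)\neq0$. For $h\in H(\A)$, the product formula gives
\[ 1=|(h^{-1}\xi,h^{-1}\xi)|_\A\le\|h^{-1}\xi\|^2. \]
By (\ref{E:height}) we have $\hgt(\eta_Th)\le1$, so that $\theta_s(\eta_Th)=f_s(\eta_Th)$. Integrating first over $H_T(F)\backslash H_T(\A)$, we find that the open orbits contribute $J(f_s)$.

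\emph{The closed orbit.} Its contribution is $\int_{P_H(F)\backslash H(\A)}\theta_s(h)\,dh$. Use the Iwasawa decomposition, with $y=\hgt(m(a,a^\iota))=|\det a|^2$. The modulus character of $P_H$ is $y^{(n-1)/2}$, while $f_s$ and $M(s)f_s$ scale by $y^{n/2+s}$ and $y^{n/2-s}$ respectively. After normalizing the measure, we obtain
\[ \cL(f_s)\int_0^Yy^{s+1/2}\,\frac{dy}{y}-\cL(M(s)f_s)\int_Y^\infty y^{1/2-s}\,\frac{dy}{y}. \]

This proves (\ref{E:MS}) for $\re s\gg0$. All terms other than $J(f_s)$ are meromorphic on $\C$, and the proposition follows.
\end{proof}

\subsection{\bf Comparison of poles.}
The left side of (\ref{E:MS}) has no worse a pole at $s=\half$ than $M(s)f_s$ has. The last term has an additional pole there, which only $J(f_s)$ can cancel. More precisely, if $f_s$ and $M(s)f_s$ are both holomorphic at $s=\half$, then
\begin{equation}\label{E:res}
 \Res_{s=1/2}J(f_s)=\cL(M(s)f_s)\big|_{s=1/2}.
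\end{equation}
Applying this to $(s-\half)f_s$ and using (\ref{E:GK}), we obtain:

\begin{thm}\label{T:inner}
Let $f_s=\otimes_vf_{v,s}$ be a flat section, and let $S$ be as in (\ref{E:GK}). Then
\[ \lim_{s\to1/2}(s-\half)^2J(f_s)=c^S(\pi)\prod_{v\in S}\cL_v\big(M_v(\half)f_{v,1/2}\big). \]
\end{thm}

The left side is made of the global forms $P_T\otimes P_T$. By Proposition \ref{P:local}, each factor on the right is made in the same way of the local forms $\cP_T$, when $f_{v,1/2}$ is supported in an open orbit.

\begin{cor}\label{C:crit}
Let $v_0$ be a place of $F$. Suppose that for each $v\neq v_0$ there is a $T_v$ with $\cP_{T_v}\ne0$ on $\pi_v$. Suppose further that one of the following holds:
\begin{itemize}
\item[(i)] there is a $T_{v_0}$ with $\cP_{T_{v_0}}\neq0$ on $\pi_{v_0}$;
\item[(ii)] $v_0$ is finite and $\pi_{v_0}$ is a discrete series representation.
\end{itemize}
Then $\pi$ is distinguished.
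\end{cor}

\begin{proof}
Choose $S$ containing $v_0$. For $v\in S\smallsetminus\{v_0\}$, Proposition \ref{P:local} gives a vector $f_v$ with $\cL_v(M_v(\half)f_v)\ne0$. By continuity, we may take it to be $K_v$-finite. In case (i) we do the same at $v_0$, and Theorem \ref{T:inner} shows that $J$ is not identically zero.

In case (ii), choose $f'\in I_{v_0}(-\half)$ with $\cL_{v_0}(f')\ne0$, and let $\phi_s$ be as in Lemma \ref{L:first}. Put $f_s=\phi_s\otimes\bigotimes_{v\ne v_0}f_{v,s}$. By (\ref{E:GK}), $M(s)f_s$ is holomorphic at $s=\half$. Then (\ref{E:res}) gives
\[ \Res_{s=1/2}J(f_s)=c^S(\pi)\,\cL_{v_0}(f')\prod_{v\in S\smallsetminus\{v_0\}}\cL_v\big(M_v(\half)f_v\big)\neq0. \]
In either case, some $P_T$ is nonzero on $\pi$.
\end{proof}

\section{\bf Distinction of Discrete Series}

Case (ii) of Corollary \ref{C:crit} assumes nothing about periods at $v_0$. We use this to deduce a local statement from a global one.

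\subsection{\bf Globalization.}
The construction below is the usual one with Poincar\'e series. We include it because we need to control every place.

\begin{lem}\label{L:glob}
Let $F$ be totally real and let $S_0$ be a nonempty finite set of finite places. Let $D$ be a central simple algebra of degree $n\geq 2$ over $F$ which is split outside $S_0$. For $v\in S_0$, let $\rho_v$ be an irreducible unitary representation of $D_v^\times$ with $\rho_v(-1)=1$, whose matrix coefficients have compact support modulo the centre. Then there is a unitary cuspidal representation $\pi'$ of $D^\times(\A)$ such that $\pi'_v$ is an unramified twist of $\rho_v$ for $v\in S_0$, and $\pi'_v$ is spherical at all other places, including the real ones.
\end{lem}

\begin{proof}
The product of the central characters of the $\rho_v$ defines a character of $\cO_F^\times/\{\pm1\}$. This group is a discrete subgroup of $\prod_{v|\infty}(\R^\times/\{\pm1\})$, so the inverse of the character extends to a unitary character of the latter group. Hence there is a unitary Hecke character $\omega$ which is unramified outside $S_0$, is trivial on $-1$ at each real place, and agrees on $\cO_v^\times$ with the central character of $\rho_v$ for $v\in S_0$. After unramified twists, we may assume that $\rho_v$ has central character $\omega_v$.

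Let $Z$ be the centre of $D^\times$. We choose a function $\phi=\otimes_v\phi_v$ on $D^\times(\A)$ which transforms under $Z(\A)$ by $\omega$. For $v\in S_0$, let $\phi_v$ be a matrix coefficient of $\rho_v$ with $\phi_v(1)=1$. At the other finite places, let $\phi_v$ be supported on $Z_v\GL_n(\cO_v)$ and equal to $1$ on $\GL_n(\cO_v)$.

A noncentral element of $D^\times(F)$ acts nontrivially on the symmetric space $D_\infty^\times/Z_\infty K_\infty$. There are countably many such elements, so some point $g_\infty Z_\infty K_\infty$ is fixed by none of them. The elements of $Z(F)\backslash D^\times(F)$ lying in the support of the finite part of $\phi$ form a discrete subset of $D_\infty^\times/Z_\infty$. Take $\phi_\infty$ to be right $K_\infty$-invariant, nonzero at $g_\infty$, and supported sufficiently near the chosen point. Then only $\gamma=1$ contributes to the value at $g_\infty$ of the series
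\[ g\longmapsto\sum_{\gamma\in Z(F)\backslash D^\times(F)}\phi(\gamma g). \]
This series is therefore nonzero. It has compact support modulo $Z(\A)D^\times(F)$. It is cuspidal, because the $\rho_v$ have compactly supported coefficients. Any irreducible cuspidal representation on which it has a nonzero projection will serve as $\pi'$.
\end{proof}

\begin{prop}\label{P:ds}
Let $k$ be $p$-adic and let $\delta$ be a unitary discrete series representation of $\GL_n(k)$ with $\delta(-1)=1$. Then $\cP_T\neq0$ on $\delta$ for some $T$.
\end{prop}

\begin{proof}
We may assume that $n\ge2$. By Krasner's lemma, there is a totally real field $F$ with a place $v_0$ such that $F_{v_0}\cong k$. We shall find a unitary cuspidal representation $\pi$ of $\GL_n(\A)$ such that $\pi_{v_0}$ is an unramified twist of $\delta$, and such that for every $v\ne v_0$ some $\cP_{T_v}$ is nonzero on $\pi_v$. By Corollary \ref{C:crit}(ii), $\pi$ is then distinguished. So $\Hom_{\OO(T)}(\delta,\C)\neq0$ for some $T$, and Proposition \ref{P:SV} completes the proof.

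Suppose first that $\delta$ is supercuspidal. Apply Lemma \ref{L:glob} to the matrix algebra, with $S_0=\{v_0\}$. The components at $v\neq v_0$ are generic and spherical, so they have the required property by Lemmas \ref{L:arch} and \ref{L:ind}. This proves the proposition for supercuspidal representations over every $p$-adic field.

For general $\delta$, choose a second finite place $v_1$ and a unitary supercuspidal representation $\delta_1$ of $\GL_n(F_{v_1})$ with $\delta_1(-1)=1$. Let $D$ have invariants $1/n$ at $v_0$ and $-1/n$ at $v_1$, and be split elsewhere. Apply Lemma \ref{L:glob} to the local Jacquet--Langlands transfers of $\delta$ and $\delta_1$. By the global Jacquet--Langlands correspondence \cite{Ba}, the resulting $\pi'$ transfers to a representation $\pi$ in the discrete spectrum of $\GL_n$.

The component $\pi_{v_1}$ is an unramified twist of the supercuspidal representation $\delta_1$, so $\pi$ is cuspidal. Hence $\pi_{v_0}$ is generic, and so it is an unramified twist of $\delta$. At $v_1$ the required property holds by the case already treated. At the remaining places it holds as before.
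\end{proof}

\subsection{\bf The local theorem.}
We can now answer questions (a) and (b) of the introduction.

\begin{thm}\label{T:local}
Let $k$ be a local field of characteristic zero, and let $\pi$ be an almost tempered representation of $\GL_n(k)$, for example an irreducible generic unitary one. The following are equivalent:
\begin{itemize}
\item[(i)] $\pi$ is metic;
\item[(ii)] $\cP_T\neq0$ on $\pi$ for some $T$;
\item[(iii)] $\Hom_{\OO(T)}(\pi,\C)\neq0$ for some $T$.
\end{itemize}
\end{thm}

\begin{proof}
Lemma \ref{L:arch}, Proposition \ref{P:ds} and Lemma \ref{L:ind} show that (i) implies (ii). Lemma \ref{L:conv} shows that (ii) implies (iii). Finally, (iii) implies (i) by Proposition \ref{P:nec}.
\end{proof}

\section{\bf Global Periods}

\subsection{\bf Global result.}
We come to question (c).

\begin{thm}\label{T:global}
Let $F$ be a number field, let $n\ge2$, and let $\pi$ be a unitary cuspidal representation of $\GL_n(\A)$. The following are equivalent:
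\begin{itemize}
\item[(i)] $P_T\ne0$ on $\pi$ for some invertible symmetric matrix $T$ over $F$;
\item[(ii)] for each place $v$, there is a $T_v$ with $\Hom_{\OO(T_v)}(\pi_v,\C)\neq0$;
\item[(iii)] $\pi_v$ is metic for each place $v$.
\end{itemize}
Suppose that these conditions hold. Let $S_1$ be a finite set of finite places, and for $v\in S_1$ let $T_v$ be such that $\cP_{T_v}\ne0$ on $\pi_v$. Then the matrix $T$ in (i) can be chosen to be equivalent to $T_v$ over $F_v$ for all $v\in S_1$. In particular, $P_T\neq0$ for infinitely many inequivalent $T$.
\end{thm}

\begin{proof}
It is clear that (i) implies (ii). By Theorem \ref{T:local}, conditions (ii) and (iii) are equivalent, and they imply the hypotheses of Corollary \ref{C:crit}(i). So they imply (i).

For the refinement, use Proposition \ref{P:local} to choose $f_v$ supported in $P(F_v)\eta_{T_v}H(F_v)$ for $v\in S_1$, with $\cL_v(M_v(\half)f_v)\ne0$. Choose the other components as in Corollary \ref{C:crit}. The only terms which survive in (\ref{E:J}) are those for which $T$ is equivalent to $T_v$ for all $v\in S_1$. By Theorem \ref{T:inner}, one of these terms is nonzero.

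Finally, at an unramified place every $T_v$ is allowed, as one sees by diagonalizing $T_v$ and applying Lemma \ref{L:ind}. So any finite list of classes can be avoided.
\end{proof}

For example, every cuspidal representation of $\GL_n(\A)$ which is spherical at all places is distinguished.

\subsection{\bf The metaplectic correspondence.}
We call $\pi$ a \emph{metaplectic lift} if there is a genuine automorphic representation of the double cover of $\GL_n(\A)$ whose local components correspond to those of $\pi$ at every place, in the sense of \cite{FK}. The local correspondence sends genuine discrete series to discrete series whose central character is trivial on $-1$, and it commutes with parabolic induction. So the local components of a cuspidal lift are metic. Theorem \ref{T:global} therefore gives:

\begin{cor}\label{C:jacquet}
Every cuspidal representation of $\GL_n(\A)$ which is a metaplectic lift is distinguished. Conversely, every distinguished cuspidal representation is metic at all places. Hence Jacquet's conjecture holds in both directions for any class of cuspidal representations in which the everywhere metic ones are known to be metaplectic lifts.
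\end{cor}

The conjecture is often stated with the similitude group $\GO(T)$ in place of $\OO(T)$. This makes no difference. The function $g\mapsto P_T(\pi(g)\varphi)$ is defined on the abelian group $\GO(T)(F)\OO(T)(\A)\backslash\GO(T)(\A)$, which is compact modulo the scalars. Expanding it in characters, we see that $P_T\ne0$ on $\pi$ if and only if $\pi$ has a nonzero $\GO(T)$-period against some character of the similitude factor. When $\pi$ has trivial central character, such a character is quadratic.

\subsection{\bf End remarks.}
A comparison of relative trace formulae would give more than we have proved. It would express the individual periods $P_T$ through Whittaker coefficients on the double cover, whereas Theorem \ref{T:inner} controls only a sum over $T$. On the other hand, our argument needs no fundamental lemma or transfer of orbital integrals, and it treats the dyadic and archimedean places together with the others. The double cover does not appear in the proofs. Its one trace is the condition $\delta_i(-1)=1$, which comes from the centres of the stabilizers of open orbits.

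\end{document}
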